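\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\lr}{\leftrightarrow}

\title[Mass spectrum at all energies]{The mass spectrum of the near-critical Ising model at all energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Phi^h$, $h>0$, be the near-critical scaling limit of the planar Ising magnetization field, and let $\rho$ be its mass spectral measure. We prove that $\rho$ consists of atoms and of a density which is real analytic away from the multi-particle thresholds. The thresholds form a closed countable set, and particle masses can accumulate only there. The mass operator has no singular continuous spectrum. The proof uses a complex magnetic field as a complex dilation.
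\end{abstract}
\maketitle

\section{Synopsis}
The critical Ising model on $a\Z^2$ with external field $ha^{15/8}$ has a scaling limit $\Phi^h$ \cite{CGN15,CGN16}. Camia, Jiang and Newman \cite{CJN19} showed that the spatial averages of $\Phi^h$ converge to a Gaussian process whose covariance $K$ is the Laplace transform of a mass spectral measure $\rho$. One expects $\rho$ to have an atom for each stable particle and a regular continuous part coming from states of several particles. Zamolodchikov \cite{Zam89} predicted eight particles, five of them with masses inside the continuum.

It is known that $m_1:=\inf\operatorname{supp}\rho$ is positive \cite{CJN17}. Jiang and Klausen \cite{JK26} recently proved that $\rho$ consists of isolated atoms below $2m_1$. Here we determine the nature of the spectrum at all energies, with no restriction on the number of particles. The result is an analogue, for this relativistic field theory, of the Balslev--Combes theorem \cite{BC71} on $N$-body Schr\"odinger operators. We do not compute the masses, and we do not prove asymptotic completeness.

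\section{Introduction}
\subsection{Background}
Write $x=(t,y)$ for a point of $\R^2$. Let $\la\cdot\ra_h$ be the expectation for the Ising model on $a\Z^2$ at $\beta_c$ with field $ha^{15/8}$, and $\la\cdot\,;\cdot\ra_h$ the truncated correlation. Put
\[
\Phi^a(f):=a^{-1/8}\sum_{z\in a\Z^2}\sigma_z\int_{z+[0,a)^2}f(x)\,dx,\qquad \Phi^a(A):=\Phi^a(1_A).
\]
We use the following facts \cite{CGN16,CJN17}. As $a\downarrow0$, $\Phi^a$ converges in distribution to a field $\Phi^h$ which is reflection positive and invariant under translations and rotations. For $\lambda>0$,
\begin{equation}\label{eq:scale}
\Phi^{\lambda^{15/8}h}(f)\overset{d}{=}\Phi^h(f_\lambda)\ \text{ jointly in $f$},\qquad f_\lambda(x):=\lambda^{-15/8}f(x/\lambda).
\end{equation}
If $H$ is the covariance function of $\Phi^h$, the finite measure $\rho$ of \cite{CJN19} is given by
\[
K(t):=\int_\R H(t,y)\,dy=\int_{m_1}^\infty e^{-m|t|}\,d\rho(m).
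\]

The same integration over $y$ can be applied to all observables. Let $\tau_x$ denote translation and $\vartheta$ reflection in $t$. On polynomials in $\Phi^h$ whose test functions are square integrable with compact support in $\{t>0\}$, the form
\[
(F,G):=\int_\R\operatorname{Cov}\big(\vartheta\overline F,\tau_{(0,y)}G\big)\,dy
\]
is nonnegative. It defines a separable Hilbert space $\mathbb H_0$, on which time translations act as a self-adjoint semigroup $e^{-tM}$. This is the space of non-vacuum states of zero total momentum, and $M$ is the \emph{mass operator}. By exponential clustering (see \eqref{eq:decay} below), $M\geq m_0$ for some $m_0>0$. We define the sets of \emph{masses} and of \emph{thresholds} by
\[
\cM:=\{\text{eigenvalues of }M\},\qquad \cT:=\{\mu_1+\dots+\mu_n:\ n\geq2,\ \mu_i\in\cM\}.
\]

In constructive field theory, the spectrum of weakly coupled $P(\phi)_2$ models has been analyzed in the one-, two- and three-particle regions \cite{GJS74,SZ76,CD82}. Results at all energies are available for spatially cut-off interactions \cite{DG00} and for models constructed from a given factorizing $S$-matrix \cite{Lec08}. None of these applies to $\Phi^h$. The closest result for $\Phi^h$ is that of \cite{JK26} quoted above.

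\subsection{Main results}
Fix $h>0$. Our first result concerns all states of the theory.
\begin{theorem}\label{thm:M}
The set $\cT$ is closed and countable. Every accumulation point of $\cM$ lies in $\cT$, and every eigenvalue of $M$ outside $\cT$ has finite multiplicity. The operator $M$ has no singular continuous spectrum.
\end{theorem}

Our second result concerns the two-point function.
\begin{theorem}\label{thm:rho}
The function $E\mapsto\int(m-E)^{-1}d\rho(m)$ continues meromorphically from the upper half-plane across every point of $(0,\infty)\setminus\cT$. Moreover
\begin{equation}\label{eq:main}
\rho=\sum_{m\in\cM}\rho(\{m\})\,\delta_m+\varrho(m)\,dm,
\end{equation}
where $\varrho$ is real analytic on $(0,\infty)\setminus\cT$.
\end{theorem}

\begin{remark}
Both theorems allow masses embedded in the continuum, as the $E_8$ prediction requires. If that prediction holds, the only possible singularities of $\varrho$ are the sums of two or more of the eight masses.
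\end{remark}

\begin{corollary}
The set $\cM$ is nonempty, and $\rho$ has only isolated atoms below $\min\cT$. The real-time covariance $K(it):=\int e^{-imt}d\rho(m)$ satisfies
\[
K(it)=\sum_{m\in\cM}\rho(\{m\})e^{-imt}+o(1)\quad\text{as }|t|\to\infty.
\]
\end{corollary}
\begin{proof}
The density $\varrho$ vanishes near $0$, hence on $(0,\inf\cT)$ by analyticity. Since $\rho\ne0$, it follows that $\cM\neq\emptyset$. The last claim follows from \eqref{eq:main} and the Riemann--Lebesgue lemma.
\end{proof}

By \eqref{eq:scale}, giving $h$ a phase amounts to dilating space-time by a complex number. As in \cite{AC71,BC71}, this should turn the continuous spectrum away from the real axis. To use this, we construct a transfer matrix at complex $h$ and show that its essential spectrum consists of products of two points of its spectrum. We then show that each isolated eigenvalue is a pole of a correlation function of the field, where rotation invariance restricts its position. An induction on the energy completes the proof.

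Several ingredients are adapted from earlier work. The expansion in Section~\ref{sec:complex} is in the spirit of Olivieri and Picco \cite{OP90}, and its input is a near-critical form of the theorem that weak mixing implies strong mixing in the plane \cite{MOS94}. Proposition~\ref{prop:HVZ} is modelled on the HVZ theorem \cite{RS78}. The view of transfer matrices as cluster operators goes back to Minlos, Sinai and Malyshev; see \cite{MM95}. The sources for the probabilistic estimates are given in the appendices.

\section{Proof of the main results}
By \eqref{eq:scale} it suffices to prove the theorems for $\Phi^1$. From now on $h$ denotes a complex field near $1$, and $\zeta:=h-1$. We take $a=2^{-n}$, fix a free ultrafilter on this sequence, and write $\lim_a$ for the limit along it. Constants do not depend on $a$. Rectangles have sides parallel to the axes, and $\la\cdot\ra_D^\xi$ is the expectation in a rectangle $D$ at $h=1$ with boundary condition $\xi$.

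\subsection{Estimates at real field}
The first two lemmas are proved in Appendix~\ref{app:mix}, and the third in Appendix~\ref{app:complete}.

\begin{lemma}\label{lem:basic}
\textup{(i)} Let $A\subset\operatorname{int}A'$ be rectangles. For every real external field, the laws of $\sigma_A$ given two configurations outside $A'$ have ratio at most $C$. The constant depends only on the shape of $(A,A')$, not on its scale.

\textup{(ii)} Let $h\in[0,2]$, and freeze the spins on parts of a bounded number of horizontal and vertical lines. For real $f$ supported in a fixed bounded set, the conditional expectation of $e^{\Phi^a(f)}$ is at most $\exp(C\|f\|_2+C\|f\|_2^2)$.
\end{lemma}

\begin{lemma}\label{lem:strong}
Let $h=1$ and let $D$ be a rectangle with sides at most $L$. Freeze the spins on $\partial D$ and on parts of at most two more horizontal or vertical lines. Changing the frozen values on a set $S$ changes the law of the spins at distance at least $L/20$ from $S$ by at most $CL^2e^{-c\sqrt L}$ in total variation.
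\end{lemma}

\begin{lemma}\label{lem:complete}
Let $A\subset\operatorname{int}D$ be rectangles and let $G^a$ be uniformly bounded functions of $\sigma_A$. For every $\zeta\in\C$ and $\epsilon>0$ there is a polynomial $P$ in finitely many variables $\Phi^a(f_i)$, with $P$ and the bounded functions $f_i$ independent of $a$ and with $\operatorname{supp}f_i\subset D$, such that
\[
\lim_a\max_\xi\big|\la(G^a-P)e^{\zeta\Phi^a(D)}\ra_D^\xi\big|\leq\epsilon.
\]
\end{lemma}

\subsection{Conditional expectations at complex field}\label{sec:complex}
Consider the square grid of integer side $L$. The words face, edge and vertex refer to this grid, and faces and edges are closed. A function is \emph{based on} a finite set $I$ of faces if it depends only on the spins in those faces. For such $f$, let $\|f\|_*\leq\|f\|_\infty$ be the maximum of its conditional $L^2$ norm at $h=1$ given the spins on the grid lines. Let $\fF$ be a union of edges, possibly empty, whose spins we call frozen. For real $h$ put $E^h_\fF f:=\la f\mid\sigma_\fF\ra_h$.

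\begin{proposition}\label{prop:exp}
There is a universal integer $C_0$ with the following property. For each $\epsilon\in(0,1/2]$ there are $L$ and $\delta>0$ such that, for all small $a$ and all $\fF$, $E^h_\fF$ continues analytically to $|h-1|<\delta$. For $f$ based on $I$ one has $E^h_\fF f=\sum_\gamma f_\gamma$, where $\gamma$ runs over a set of \emph{histories}, each with a number $b(\gamma)\geq0$ of defects, and:
\begin{enumerate}
\item[(a)] $f\mapsto f_\gamma$ is linear, $\|f_\gamma\|_\infty\leq n_\gamma\|f\|_*$, and $\sum_\gamma\epsilon^{-b(\gamma)}n_\gamma\leq4^{|I|}$.
\item[(b)] There is a set $X_\gamma\supset I$ of at most $C_0(|I|+b)$ faces, within distance $C_0(b+1)L$ of $I$, each of whose components meets $I$. The term $f_\gamma$ depends only on the frozen spins in $X_\gamma$, and the map $f\mapsto f_\gamma$ depends on $\fF$ only through $\fF\cap X_\gamma$. If $\operatorname{dist}(I,\fF)\geq C_0L$, then $f_\gamma$ depends on at most $C_0b$ edges of $\fF$.
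\item[(c)] If $I=I_1\cup I_2$ and $\operatorname{dist}(I_1,I_2)>2C_0(R+2)L$, the histories with $b\leq R$ are the pairs of histories for $I_1$ and $I_2$ with $b_1+b_2\leq R$, and the corresponding maps are tensor products.
\end{enumerate}
\end{proposition}

\begin{proof}
We use three families of open boxes. The first consists of the interiors of the faces. The second contains, for each edge $e$, a box $D_e$, equal to $(L/10,9L/10)\times(-L/20,L/20)$ when $e=[0,L]\times\{0\}$. The third contains the boxes $D_v=v+(-2L/5,2L/5)^2$ around the vertices. We call $v+[-L/5,L/5]^2$ the \emph{core} of $v$.

Let $\pi_D^h$ average over the unfrozen spins of a box $D$ with the Gibbs weights at field $h$. By Lemma~\ref{lem:basic}(ii), for fixed $L$ and small $\delta$, $\pi^h_D$ is analytic in $h$, and its density with respect to $\pi_D^1$ is close to $1$ in $L^2$, uniformly in $a$ and in the boundary condition. A \emph{round} applies these operators to $f$ for the faces of $I$, then for their edges, then for their vertices.

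After the first step we have a function of the spins on the grid lines, bounded by $2^{|I|}\|f\|_*$. For each edge write $\pi^h_{D_e}=\pi_e^\circ+\pi_e'$. Here $\pi^\circ_e$ is $\pi^1_{D_e}$ with the boundary spins outside the cores replaced by $+1$. These spins are at distance $L/20$ from $e$. By Lemma~\ref{lem:strong}, $\pi_e'$ has norm at most $\epsilon'$ on functions of the grid lines, where $\epsilon'$ is as small as we wish for $L$ large and then $\delta$ small. Expand the product over edges, and call $e$ a defect if $\pi'_e$ is chosen.

At an endpoint $v$ of a defective edge, apply $\pi^h_{D_v}$ as it is. At any other vertex, the current function depends on the unfrozen spins of $\overline{D_v}$ only through those in the core. There write $\pi^h_{D_v}=\pi_v^\circ+\pi_v'$, where $\pi_v^\circ$ is $\pi^1_{D_v}$ with all unfrozen boundary spins replaced by $+1$. Again $\pi_v'$ has norm at most $\epsilon'$, and we call $v$ a defect if it is chosen.

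One round thus produces terms $f_B$, indexed by subsets $B$ of a set of at most $8|I|$ edges and vertices, with
\[
\|f_B\|_\infty\leq2^{|I|}(4\epsilon')^{|B|}\|f\|_*.
\]
The term $f_B$ depends on unfrozen spins only in the faces touching $B$, of which there are at most $6|B|$. If $B=\emptyset$ we stop. Otherwise we apply another round, based on these faces. A history is the resulting finite sequence of sets $B$, and $b$ is the sum of their sizes. We may take $n_\gamma=2^{|I|}(2^8\epsilon')^b$.

Let $x_0>0$ satisfy $(1+64x_0)^8\le2$. Induction on the number of rounds gives
\[
\sum_\gamma x_0^{b}\leq\sum_Bx_0^{|B|}2^{6|B|}\leq2^{|I|},
\]
and the same bound holds for the sequences not yet stopped after a given round. This proves (a) when $2^8\epsilon'\leq x_0\epsilon$, and it shows that the unstopped terms tend to zero. For real $h$, each $\pi^h_D$ preserves $\la\cdot\mid\sigma_\fF\ra_h$, so the sum is $E^h_\fF f$. Finally let $X_\gamma$ consist of the faces that touch a face used in some round. Then (b) and (c) are immediate.
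\end{proof}

We put $\la\cdot\ra_h:=E^h_\emptyset$ also for complex $h$. The Markov and tower properties of conditional expectations extend to complex $h$ by analyticity. By (a)--(c), if $f$ and $g$ are based on sets $I$ and $I'$ at distance $d>0$, then
\begin{equation}\label{eq:decay}
|\la f;g\ra_h|\leq C4^{|I|+|I'|}e^{-cd}\|f\|_*\|g\|_*.
\end{equation}
Similarly, $\|E^h_\fF f-\la f\ra_h\|_\infty\le C4^{|I|}e^{-c\operatorname{dist}(I,\fF)}\|f\|_*$. If $D$ is a rectangle made of faces and $f$ depends on the spins in $D$, then
\begin{equation}\label{eq:box}
E^h_{\partial D}f(\xi)=\frac{\la fe^{\zeta\Phi^a(D)}\ra_D^\xi}{\la e^{\zeta\Phi^a(D)}\ra_D^\xi},\qquad
\frac1{\la e^{\zeta\Phi^a(D)}\ra_D^\xi}=E^h_{\partial D}\big[e^{-\zeta\Phi^a(D)}\big](\xi).
\end{equation}
By (a), the last quantity is bounded uniformly in $a$ and $\xi$.

\subsection{The transfer matrix}
Let $\mathbb L=\{t=0\}$, $t_0=(C_0+2)L$, $\tau=\tau_{(t_0,0)}$ and $U=\tau_{(0,L)}$. On functions of the spins of $\mathbb L$, modulo constants, define
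\[
Tf:=E^h_{\mathbb L}[\tau f].
\]
Divide $\mathbb L$ into the blocks $\{0\}\times[jL,(j+1)L)$, $j\in\Z$. For finite nonempty $I\subset\Z$, let $\cB^a_I$ be the space, with the sup norm, of functions of the blocks in $I$ which vanish whenever one of these blocks is identically $+1$. By inclusion-exclusion, a function $f$ of finitely many blocks is uniquely a constant plus $\sum_If_I$, with $f_I\in\cB_I^a$ and $\|f_I\|\leq2^{|I|}\|f\|$.

To obtain statements uniform in $a$, let $\cB_I$ be the ultraproduct of the $\cB^a_I$. Its elements are bounded families $(f^a)$ with norm $\lim_a\|f^a\|$, modulo families of norm zero. For $I=\{i_1<\dots<i_n\}$ set
\[
g(I):=\prod_{l<n}(i_{l+1}-i_l),\qquad w(I):=\kappa^{|I|}g(I),
\]
with $\kappa$ chosen below. Let $\cB$ be the direct sum of the $\cB_I$ with norm $\sum_Iw(I)\|f_I\|$. The factor $g$ will make it negligible that a distant cluster of blocks disappears under $T$.

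We consider matrices $A=(A_{J,I})$ that commute with $U$ and whose entries lie in the ultraproducts of the spaces of linear maps $\cB^a_I\to\cB^a_J$. The norm of column $I$ is $\sum_J\|A_{J,I}\|w(J)/w(I)$, and $\|A\|$ is the supremum of the column norms. We say that $A$ has \emph{range} $R$ if $A_{J,I}=0$ whenever the Hausdorff distance $d_H(I,J)$ exceeds $R$. The closure of the finite-range matrices is a unital Banach algebra $\fA$. Let $T^{(R)}$ be obtained from $T$ by deleting the entries with $d_H(I,J)>R$.

\begin{lemma}\label{lem:T}
For suitable $\kappa$ and $\epsilon$ the following hold.
\begin{enumerate}
\item[(i)] Column $I$ of $T$ has norm at most $2^{-|I|}$. In particular $\|T\|\leq1/2$.
\item[(ii)] $\|T-T^{(R)}\|\to0$ as $R\to\infty$. In particular $T\in\fA$.
\item[(iii)] Fix $R$ and $N$. As $\min I_2-\max I_1\to\infty$,
\[
\|T_{J_1\cup J_2,I_1\cup I_2}-T_{J_1,I_1}\otimes T_{J_2,I_2}\|\to0,
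\]
uniformly over $|I_i|\leq N$ and $d_H(I_i,J_i)\leq R$.
\item[(iv)] Each entry of $T$ is a norm limit of entries of finite rank.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:exp} to $\tau f$ with $f\in\cB_I$. A history with $b=0$ gives a constant. One with $b\geq1$ gives a function of at most $Cb$ blocks. These blocks lie in the projection $\tilde I$ of $X_\gamma$ to $\mathbb L$, which is obtained from $I$ by successively adding neighbouring points and has at most $C(|I|+b)$ elements.

Adding a neighbouring point does not increase $g$, and deleting a point at most doubles it. Hence $g(J)\leq2^{|\tilde I|}g(I)$ for $J\subset\tilde I$. The contribution of $\gamma$ to the norm of column $I$ is therefore at most $n_\gamma(2^C/\kappa)^{|I|}(8\kappa)^{Cb}$, with $C$ universal. Take $\kappa=2^{C+4}$ and $\epsilon=(8\kappa)^{-C}/2$. Then the histories with $b\geq R'$ contribute at most $4^{-|I|}2^{-R'}$. This proves (i).

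For (ii) it now suffices to consider $|I|\leq N$ and $b\leq R'$. Then $n:=|\tilde I|$ is bounded and $\tilde I$ lies within a bounded distance of $I$. If $R$ is large and $d_H(I,J)>R$, some $i\in I$ is at distance more than $R$ from $J$. So $\tilde I$ has a gap of length at least $R/n$ between $i$ and each of its neighbours in $J$. A gap of $J$ is at most $n$ times the largest gap of $\tilde I$ that it contains. Thus $g(J)\leq n^{n+1}R^{-1}g(\tilde I)$, and (ii) follows. Part (iii) follows from (a) and (c).

For (iv), take nested rectangles $A_1\subset\operatorname{int}A_2$, $A_2\subset\operatorname{int}D$ around the support of $\tau f$, with $D$ made of faces and disjoint from $\mathbb L$. By \eqref{eq:box}, $T_{J,I}$ is the map $f\mapsto\la(\tau f)e^{\zeta\Phi^a(D)}\ra_D^\xi$ followed by a bounded map. Integrate successively over $A_1$, $A_2\setminus A_1$ and $D\setminus A_2$. By Lemma~\ref{lem:basic}, the last two steps have bounded kernels with respect to the laws of the spins on $\partial A_1$ and $\partial A_2$. The middle step is then Hilbert--Schmidt, so it is within $Cn^{-1/2}$ of rank $n$ as a map between $L^2$ spaces, uniformly in $a$. The last step is bounded from $L^2$ to $L^\infty$.
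\end{proof}

We fix $\kappa$, $\epsilon$, $L$ and $\delta$ accordingly. Let $\cX\subset\cB$ be the sum of the $\cB_I$ with $\min I=0$. Let $\fA_0\subset\fA$ be the subalgebra of matrices with $A_{J,I}=0$ unless $\min J=\min I$. It acts faithfully on $\cX$.

A finite-range matrix is a finite sum $A=\sum_nU^nA_n$ with $A_n\in\fA_0$. For real $k$ put $A(k):=\sum_ne^{ikn}A_n$. This extends to a contractive homomorphism $\fA\to\fA_0$. If $q_k:\cB\to\cX$ is defined by $q_kU^jx=e^{ikj}x$ for $x\in\cX$, then $q_kA=A(k)q_k$.

Allan's local principle \cite{All68} states that an element of a unital Banach algebra is invertible if it is invertible modulo the closed ideal generated by each maximal ideal of a closed unital central subalgebra. We apply it to the subalgebra generated by $U^{\pm1}$. Since $A-A(k)$ lies in the closed ideal generated by $U-e^{ik}$, we obtain:
\begin{equation}\label{eq:allan}
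\text{if $A(k)$ is invertible in $\fA_0$ for all real $k$, then $A$ is invertible in $\fA$.}
\end{equation}
Let $\Sigma\subset\{|z|\leq1/2\}$ be the spectrum of $T$ in $\fA$, and let $\Sigma^2:=\{z_1z_2:z_1,z_2\in\Sigma\}$.

\begin{proposition}\label{prop:HVZ}
Let $\cD$ be a connected open set which contains $\{|z|>1\}$ and is disjoint from $\Sigma^2\cup\{0\}$. For each $k$, the resolvent $(z-T(k))^{-1}$ on $\cX$ is meromorphic in $\cD$, with principal parts of finite rank. Every point of $\Sigma\cap\cD$ is a pole for some $k$.
\end{proposition}

\begin{proof}
Fix $z\in\cD$. In the projective tensor product $\fA\hat\otimes\fA$, the elements $T\otimes1$ and $1\otimes T$ commute and have spectra in $\Sigma$. So $z-T\otimes T$ is invertible there. Choose a finite sum $G=\sum A_i\otimes B_i$ of products of finite-range matrices with $\|(z-T\otimes T)G-1\|<1/20$. The same bound holds with $T^{(R)}$ in place of $T$ for large $R$.

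Suppose $I=I_1\cup I_2$ with a gap $d=\min I_2-\max I_1$ that is large compared with the ranges involved. Then $A\otimes B$ defines a column at $I$, with entries $A_{J_1,I_1}\otimes B_{J_2,I_2}$ in the rows $J_1\cup J_2$. Tensor products of maps between sup-norm spaces multiply norms. Also $w(I)=w(I_1)w(I_2)d$, and the gap changes by a bounded amount. So this column has norm at most $2\|A\|\|B\|$. The construction respects products when $d$ is large.

Define $Q\in\fA$ column by column. If $|I|\leq N$ and $I$ has a gap of length at least $d$, use $G$ at the first such gap. Otherwise use $z^{-1}$ times the identity. For large $d$, $\|Q\|$ has a bound independent of $N$ and $d$. We choose $R$, then $N$, then $d$ large, and examine the columns of $(z-T)Q-1$.

In columns of the first kind, replace $T$ by $T^{(R)}$ using Lemma~\ref{lem:T}(ii), and then by $T^{(R)}\otimes T^{(R)}$ using (iii). These columns have norm less than $1/4$. Columns with $|I|>N$ have norm at most $2^{-N}/|z|$. Up to translation there are finitely many remaining columns, and by (iv) they can be approximated by columns with finitely many entries of finite rank. Hence
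\begin{equation}\label{eq:param}
(z-T)Q=1-A-B,
\end{equation}
where $\|A\|<1/2$ and $B$ has, up to translation, finitely many nonzero entries, all of finite rank.

So $z-T(k)$ is right invertible modulo compact operators, and is therefore semi-Fredholm. The index is constant on $\cD$ \cite[Ch.~IV, \S5]{Kat} and is zero for large $z$. The analytic Fredholm theorem gives the first claim.

If $z-T(k)$ has a bounded inverse $V$ on $\cX$, then \eqref{eq:param} gives
\[
V=\big(Q(k)+VB(k)\big)\big(1-A(k)\big)^{-1}.
\]
The matrix $VB(k)$ has finite rank and finitely many nonzero columns, so it belongs to $\fA_0$. Thus $V\in\fA_0$, and the second claim follows from \eqref{eq:allan}.
\end{proof}

\subsection{Correlation functions}
Let $\mathcal E$ be the space of functions $f$ with $e^{r|x|}f\in L^2(\R^2)$ for all $r$. A \emph{monomial} is a product $\prod_{i\leq d}\Phi(f_i)$ with $f_i\in\mathcal E$. It is \emph{Hermite} if each $f_i$ has the form $(t+iy)^j(t-iy)^le^{-t^2-y^2}$. These functions span a dense subspace of $\mathcal E$.

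Restricting each $f_i$ to a face $Q_i$ decomposes a monomial into \emph{pieces}. A piece is based on at most $d$ faces. By Lemma~\ref{lem:basic}(ii), its norm $\|\cdot\|_*$ is at most $C\prod_i\|f_i\|_{L^2(Q_i)}$. This decays faster than any exponential of the distance from the origin to the farthest $Q_i$. All sums over pieces below converge for this reason.

For monomials $F$ and $G$ define
\[
C^h_{F,G}(x):=\lim_a\la F;\tau_xG\ra_h,\qquad \hat C^h_{F,G}(E,p):=\int_{\R^2}e^{Et-ipy}\,C^h_{F,G}(t,y)\,dt\,dy.
\]
The function $C^h_{F,G}$ is analytic in $h$, and for real $h$ it is a covariance of $\Phi^h$. By \eqref{eq:decay} it decays exponentially. So $\hat C^h_{F,G}$ is analytic for $|\operatorname{Re}E|,|\operatorname{Im}p|<c_0$, for a constant $c_0\in(0,m_0/2)$.

\begin{lemma}\label{lem:KL}
\textup{(i)} $\hat C^1_{F,G}(E,0)$ continues analytically to $\C\setminus\pm[m_0,\infty)$. For each $E_*>0$ there are vectors $[G]\in1_{[0,E_*]}(M)\mathbb H_0$ such that
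\[
\hat C^1_{F,G}(E,0)-\big([\vartheta\overline F],(M-E)^{-1}[G]\big)
\]
is analytic near $(0,E_*)$. The vectors $[G]$ with $G$ Hermite span a dense subspace of $1_{[0,E_*]}(M)\mathbb H_0$.

\textup{(ii)} Let $\lambda=e^{i\varphi}$, with $0<\varphi<\pi/8$ so small that $h=\lambda^{15/8}$ satisfies $|h-1|<\delta$. For Hermite $F,G$ and real $p$, $\hat C^h_{F,G}(\cdot,p)$ continues analytically to $\C\setminus\pm\Gamma_p$, where
\[
\Gamma_p:=\big\{\sqrt{\lambda^2m^2+p^2}:m\geq m_0\big\}.
\]
If $F_\lambda$ denotes $F$ with its test functions transformed as in \eqref{eq:scale}, then near $(E,p)=(0,0)$
\begin{equation}\label{eq:dil}
\hat C^h_{F,G}(E,p)=\lambda^{-2}\hat C^1_{F_\lambda,G_\lambda}(E/\lambda,p/\lambda).
\end{equation}
The same identity holds with $F_{1/\lambda},G_{1/\lambda}$ in place of $F,G$.
\end{lemma}

\begin{proof}
(i) Take pieces $F'$ and $G'$, and shift them by times $-s_1$ and $s_2$ into $\{t<0\}$ and $\{t>0\}$. The shifts are at most linear in the distance of the faces from the origin. Let $u,v\in\mathbb H_0$ be the vectors defined by the shifted $\vartheta\overline{F'}$ and $G'$, and put $s=s_1+s_2$.

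The region $t>s$ contributes $e^{Es}(u,(M-E)^{-1}v)$ to $\hat C^1$. The region $t<-s'$, for a similar $s'$, gives an expression of the same form in $-E$, and the rest is entire. Since $(e^{Es}-e^{ms})/(m-E)$ is entire, the claim holds with
\[
[G']:=1_{[0,E_*]}(M)e^{s_2M}v.
\]
Now sum over pieces. The vector $[G]$ is multilinear and continuous in the test functions, which gives the density.

(ii) For real $\lambda$, \eqref{eq:dil} is \eqref{eq:scale}. For Hermite $f$, the maps $\lambda\mapsto f_{\lambda^{\pm1}}$ are analytic with values in $\mathcal E$, so both identities extend to complex $\lambda$.

A rotation by an angle $\alpha$ multiplies $F_\lambda$ and $G_\lambda$ by factors of the form $e^{in\alpha}$. By rotation invariance, the power series of $\hat C^1_{F_\lambda,G_\lambda}$ therefore has the form $(E\pm p)^{n}u(E^2-p^2)$ for some $n\geq0$. Taking $p=0$ and using (i), we see that $u$ continues analytically to $\C\setminus[m_0^2,\infty)$. Hence
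\[
\hat C^h_{F,G}(E,p)=\lambda^{-2-n}(E\pm p)^nu\big((E^2-p^2)/\lambda^2\big).
\]
Both sides are analytic near $\{0\}\times\R$, so this holds for all real $p$. The right side gives the continuation.
\end{proof}

The next proposition identifies the poles of the resolvent with poles of correlation functions.

\begin{proposition}\label{prop:poles}
Let $\cD$ be as in Proposition~\ref{prop:HVZ}, and let
\[
\Omega:=\{E:\operatorname{Re}E>-c_0,\ e^{-t_0E}\in\cD\}.
\]
\begin{enumerate}
\item[(i)] For all monomials $F,G$ and real $p$, $\hat C^h_{F,G}(\cdot,p)$ extends meromorphically to $\Omega$. It has poles only where $e^{-t_0E}$ is a pole of $(z-T(pL))^{-1}$. Each residue is a bilinear form of finite rank in $(F,G)$.
\item[(ii)] If $z_0\in\cD$ is a pole of $(z-T(k))^{-1}$, there are Hermite $F,G$ and a real $p$ for which this extension has a pole at some $E$ with $e^{-t_0E}=z_0$.
\end{enumerate}
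\end{proposition}

\begin{proof}
Call a uniformly bounded family of functions of the spins in a fixed rectangle a \emph{local observable}. If $F$ is a piece or a local observable in $\{t<0\}$, then by \eqref{eq:decay}
\[
\ell_F(x):=\sum_{j\in\Z}e^{-ikj}\lim_a\la F;U^jx\ra_h
\]
is a bounded functional on $\cX$. If $G$ is one in $\{t>t_0\}$, put $v_G:=q_kE^h_{\mathbb L}G\in\cX$. The proof of Lemma~\ref{lem:T}(i) bounds $\|v_G\|$, for a piece, by $\|G\|_*$ times a polynomial in its diameter. By the Markov property, $\ell_{\tau^{-1}F}=\ell_FT(k)$ and $v_{\tau G}=T(k)v_G$.

For a piece or local observable in general position, set
\[
\ell_F(z):=z^{-n_1}\ell_{\tau^{-n_1}F},\qquad v_G(z):=z^{-n_2}v_{\tau^{n_2}G},
\]
where $n_1,n_2\geq0$ are the smallest shifts that are admissible. For monomials, sum over pieces. The results are analytic in $z\neq0$. For $|z|>1$,
\begin{equation}\label{eq:gen}
\begin{split}
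Z_{F,G}(z)&:=\sum_{n\geq0}\sum_{j\in\Z}z^{-n}e^{-ikj}C^h_{F,G}(nt_0,jL)\\
&=z\,\ell_F(z)\,(z-T(k))^{-1}v_G(z)+\text{a function analytic in }z\ne0.
\end{split}
\end{equation}
With $k=pL$ we also have
\begin{equation}\label{eq:cell}
\hat C^h_{F,G}(E,p)=\int_0^{t_0}\!\!\int_0^Le^{Et-ipy}Z_{F,\tau_{(t,y)}G}(e^{-t_0E})\,dy\,dt+\int_{\{t<0\}}e^{Et-ipy}C^h_{F,G}.
\end{equation}
The last term is analytic for $\operatorname{Re}E>-c_0$. So (i) follows from Proposition~\ref{prop:HVZ}.

For (ii), let $\Pi\neq0$ be the leading coefficient of the resolvent at $z_0$. It satisfies $\Pi T(k)=T(k)\Pi=z_0\Pi$. Hence
\[
B(F,G):=\ell_F(z_0)\,\Pi\,v_G(z_0)
\]
does not change if we use larger shifts $n_1,n_2$. It is bilinear, and continuous in the test functions. Suppose that the conclusion of (ii) fails. We show in three steps that $\Pi=0$.

\emph{Step 1: $B$ vanishes on monomials.} Let $F,G$ be Hermite and $e^{-t_0E_0}=z_0$. Consider \eqref{eq:cell} at the points $E=E_0+2\pi in/t_0$, $p=(k+2\pi j)/L$, with $n,j\in\Z$. Its leading coefficients there are, up to nonzero factors, the Fourier coefficients on $[0,t_0]\times[0,L]$ of the continuous function
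\[
e^{E_0t-iky/L}B(F,\tau_{(t,y)}G).
\]
They all vanish, so $B(F,G)=0$. By density this holds for all monomials.

\emph{Step 2: $B$ vanishes on local observables.} Let $G$ be a local observable in the interior of a rectangle $D$ made of faces, and let $P$ be as in Lemma~\ref{lem:complete}. By the tower property,
\[
B(F,G-P)=B\big(F,E^h_{\partial D}(G-P)\big).
\]
By \eqref{eq:box} and Lemma~\ref{lem:complete}, this can be made arbitrarily small. So $B(F,G)=0$ for monomials $F$. The same argument in the first variable gives $B(F,G)=0$ for local $F$. Taking $G\in\cB_I$ and using density, we get $\ell_F\Pi=0$ for every local $F$ in $\{t<0\}$.

\emph{Step 3: these functionals separate the range of $\Pi$.} Let $x\in\operatorname{Ran}\Pi$. Put $\fF_n=\{0\}\times[-nL,nL]$. Choose any family of configurations $\eta$ on $\fF_n$, and let
\[
F:=1\{\sigma_{\fF_n}=\eta\}\big/\la1\{\sigma_{\fF_n}=\eta\}\ra_1.
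\]
Let $D\subset\{t<t_0\}$ be a rectangle made of faces with $\fF_n$ in its interior. By Lemma~\ref{lem:basic} and \eqref{eq:box}, $E^h_{\partial D}F$ is uniformly bounded, so it is a local observable. Step 2, after a shift by $\tau$, gives
\[
\sum_je^{-ikj}\lim_a\la F;\tau U^jx\ra_h=0.
\]
For every $X$ we have $\la F;X\ra_h=\la F\ra_h\big(E^h_{\fF_n}X(\eta)-\la X\ra_h\big)$. Summing this over $X=\Phi^a(Q)$, for half-open faces $Q$, gives
\[
\frac{d}{dh}\la F\ra_h=\la F\ra_h\sum_Q\Big(E^h_{\fF_n}[\Phi^a(Q)](\eta)-\la\Phi^a(Q)\ra_h\Big).
\]
The sum is bounded by a constant $C_n$, by the estimate following \eqref{eq:decay}. Since $\la F\ra_1=1$, we get $|\la F\ra_h|\geq e^{-C_n\delta}$. We may therefore divide by $\la F\ra_h$. As $\eta$ was arbitrary, taking the component in $\cB_J$ gives
\[
\sum_je^{-ikj}\big(E^h_{\fF_n}\tau U^jx\big)_J=0
\]
for each $J$ and all large $n$.

Only histories whose set $X_\gamma$ meets $J$ contribute to this sum. By Proposition~\ref{prop:exp}(a),(b), their total over $j$ is at most $C_J\sum_I|I|4^{|I|}\|x_I\|<\infty$. Each such term agrees with the corresponding term for $\mathbb L$ when $n$ is large. By dominated convergence, $\sum_je^{-ikj}(TU^jx)_J=0$ for all $J$. This says that $T(k)x=0$. Since $T(k)x=z_0x$, we conclude that $x=0$, a contradiction.
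\end{proof}

\subsection{Induction on the energy}
\begin{proof}[Proof of Theorems \ref{thm:M} and \ref{thm:rho}]
Fix a large $E_*$. Choose $\lambda=e^{i\varphi}$ and $h=\lambda^{15/8}$ as in Lemma~\ref{lem:KL}(ii), with $E_*\tan\varphi<\pi/t_0$. Let
\[
S:=\{re^{i\alpha}:r\geq0,\ 0\leq\alpha\leq\varphi\}.
\]
This sector is closed under addition. It contains every $\Gamma_p$, and $\Gamma_p$ meets the ray $\lambda\R_+$ only if $p=0$. For $r\geq r_*:=e^{-t_0E_*}$ put $\cD_r:=\{|z|>r\}\setminus e^{-t_0S}$. The set $\cD_r$ is connected. So is the corresponding set $\Omega_r$ of Proposition~\ref{prop:poles}, which is a vertical strip with disjoint wedges removed. Also $\Omega_r$ is disjoint from $\pm\Gamma_p$.

\emph{The spectrum lies in the sector.} We claim that $\Sigma\cap\cD_{r_*}=\emptyset$. We know that $\Sigma\cap\cD_{1/2}=\emptyset$. Suppose $\Sigma\cap\cD_r=\emptyset$, and let $r'=\max(r/2,r_*)$. If $z_1,z_2\in\Sigma$ and $|z_1z_2|>r'$, then $|z_i|>r$, so $z_1z_2\in e^{-t_0S}$. Thus Proposition~\ref{prop:HVZ} applies to $\cD_{r'}$. A point of $\Sigma\cap\cD_{r'}$ would give, by Proposition~\ref{prop:poles}(ii), a pole of some $\hat C^h_{F,G}(\cdot,p)$ in $\Omega_{r'}$. This contradicts Lemma~\ref{lem:KL}(ii). The claim follows after finitely many steps.

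\emph{The edge of the sector.} For $m\in(0,E_*)$ put $z_m:=e^{-t_0\lambda m}$, and let
\[
\Theta:=\{m\in(0,E_*):z_m\in\Sigma\}.
\]
Suppose $z_m=z_1z_2$ with $z_i\in\Sigma$. By the claim, $z_i=e^{-t_0E_i}$ with $E_i\in S$. Our choice of $\varphi$ forces $E_1+E_2=\lambda m$, so both $E_i$ lie on $\lambda\R_+$. Hence $z_m\in\Sigma^2$ only if $m\in\Theta+\Theta$.

If $m\notin\Theta+\Theta$, Propositions~\ref{prop:HVZ} and~\ref{prop:poles} therefore apply to the union of $\cD_{r_*}$ and a small disc around $z_m$. If moreover $m\in\Theta$, some $\hat C^h_{F,G}(\cdot,p)$ with $F,G$ Hermite has a pole at a point $\lambda m+2\pi in/t_0$. This point is a limit of points of $\Omega_{r_*}$, so it must lie on $\Gamma_p$. Hence $n=0$ and $p=0$.

By \eqref{eq:dil}, $|\hat C^1_{F_\lambda,G_\lambda}(m+is,0)|\geq c/s$ as $s\downarrow0$. By Lemma~\ref{lem:KL}(i), $m$ is an eigenvalue of $M$. We have shown that $\Theta\subset\cM\cup(\Theta+\Theta)$. Since $\Theta$ is bounded away from $0$, every element of $\Theta$ is a finite sum of masses. Thus $\Theta+\Theta\subset\cT$.

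\emph{Conclusion.} Let $m\in(0,E_*)\setminus\cT$, and let $F,G$ be Hermite. By Lemma~\ref{lem:KL}(ii),
\[
\hat C^1_{F,G}(E,0)=\lambda^2\hat C^h_{F_{1/\lambda},G_{1/\lambda}}(\lambda E,0)
\]
near $E=0$. The identity persists for $|E|<E_*$ and small $\arg E>0$, because then $\lambda E\in\Omega_{r_*}$. By Proposition~\ref{prop:poles}(i), the right side is meromorphic in a disc around $m$ which does not depend on $F,G$. After shrinking the disc, its only possible pole is at $m$, and the residue has finite rank in $(F,G)$.

By Lemma~\ref{lem:KL}(i), the same is true of the continuation from the upper half-plane of $([\vartheta\overline F],(M-E)^{-1}[G])$. Hermite monomials give a total set of vectors. Hence no point of the disc other than $m$ is an eigenvalue, and the eigenspace at $m$ is finite dimensional. By Stieltjes inversion, the spectral measures of a dense set of vectors consist near $m$ of a possible atom at $m$ and a real analytic density.

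The sets $\cM$ and $\cT$ are countable because $\mathbb H_0$ is separable. Since $E_*$ is arbitrary, $M$ has no singular continuous spectrum, and $\overline{\cM}\subset\cM\cup\cT$. A bounded sequence in $\cT$ has a bounded number of summands. So its limit points are sums of at least two elements of $\overline{\cM}$, and they belong to $\cT$. This proves Theorem~\ref{thm:M}.

Finally, for $F=G=\Phi(e^{-t^2-y^2})$,
\[
\hat C^1_{F,G}(E,0)=\pi^2e^{E^2/2}\int\Big(\frac1{m-E}+\frac1{m+E}\Big)d\rho(m).
\]
The atoms of $\rho$ lie in $\cM$ by Lemma~\ref{lem:KL}(i). Theorem~\ref{thm:rho} now follows from the continuation just obtained.
\end{proof}

\appendix
\section{Two replicas and mixing}\label{app:mix}
We use the representation of Chayes, Machta and Redner \cite{CMR98}; see also \cite{AHP20,JK26}. In this appendix edges are those of $a\Z^2$, and $\Lambda_r(x)=x+[-r,r]^2$. Let $\sigma,\sigma'$ be independent Ising configurations with the same real field. An edge $uv$ with $\sigma_u=\sigma_v=-\sigma'_u=-\sigma'_v$ is declared \emph{blue} independently with probability $1-e^{-4\beta_c}$.

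Given $\sigma+\sigma'$, the spins on the disagreement set form a zero-field Ising model at $2\beta_c$, and the blue edges are its FK edges. So exchanging $\sigma$ and $\sigma'$ on blue clusters that avoid the boundary preserves the joint law $P$.

Write $\lr$ for connection within a blue cluster on which $\sigma=+1$. Such events are increasing in $\sigma$, $-\sigma'$ and the edge variables. They therefore satisfy the FKG inequality, and are most likely under the boundary conditions $(+,-)$. The exchange symmetry gives
\[
\la\sigma_x;\sigma_w\ra=4P(x\lr w),\qquad P^{+,-}(x\lr\partial)=\tfrac12\big(\la\sigma_x\ra^+-\la\sigma_x\ra^-\big).
\]

We use the following known results.
\begin{enumerate}
\item[(R1)] In a ferromagnetic Ising model with arbitrary real field, the difference between the magnetizations at a vertex under $+$ and $-$ conditions on a given set is largest at zero field. Also $\la\sigma_x;\sigma_w\ra$ is at most the zero-field two-point function \cite[Theorem 1.1 and Corollary 1.3]{DSS23}.
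\item[(R2)] At zero field, $\la\sigma_x\ra^+_{\Lambda_r(x)}\leq C(a/r)^{1/8}$. The FK crossing probability of an annulus of fixed shape is bounded away from $1$, for all boundary conditions \cite{DHN11}. Further, $\la\sigma_x\sigma_w\ra_0\sim C(a/|x-w|)^{1/4}$ as $|x-w|/a\to\infty$ \cite{CHI15}.
\item[(R3)] At zero field, a blue circuit surrounds $\Lambda_r$ in $\Lambda_{4r}$ with probability at least $c$ \cite[Lemma 2.6]{JK26}.
\item[(R4)] At $h=1$ there is $r_0>0$ such that, for large $r$, small $a$ and all boundary conditions on $\Lambda_{2r}$, a blue path joins $\Lambda_{r_0}$ to $\partial\Lambda_r$ with probability at most $Ce^{-cr}$ \cite[Corollary 2.9]{JK26}.
\end{enumerate}
By (R1) and (R2), for every field and every configuration outside $\Lambda_r(x)$,
\begin{equation}\label{eq:arm}
P(x\lr\partial\Lambda_r(x))\leq C(a/r)^{1/8}.
\end{equation}
In particular, blue clusters are finite.

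\begin{proof}[Proof of Lemma \ref{lem:basic}]
(i) Let $Z^{\eta,\xi}$ be the partition function of the annulus between $A$ and $A'$, with inner and outer boundary conditions $\eta$ and $\xi$. Put
\[
s:=\log\frac{Z^{+,+}Z^{-,-}}{Z^{+,-}Z^{-,+}}.
\]
Contract $A$ to one vertex. Choose the field at that vertex so that its effective field is $\pm s/4$ under the outer conditions $\pm$. By (R1), $\tanh(s/4)$ is at most the zero-field FK probability that the two wired boundaries are connected. By (R2), $s\leq C$. This remains true if some spins in the annulus are frozen, since they act as a field.

The function $\log Z^{\eta,\xi}$ is supermodular, because marginals preserve the FKG lattice condition \cite{KR80}. Hence
\[
Z^{\eta,\xi}Z^{\eta',\xi'}\leq e^sZ^{\eta,\xi'}Z^{\eta',\xi}
\]
for all boundary conditions, which gives (i).

For later use, exchange the replicas on the clusters of the inner boundary. As in \cite{AHP20}, this shows that under $(+,-)$ conditions on both boundaries the probability of no crossing is $e^{-s}$. So for any field and any boundary conditions,
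\begin{equation}\label{eq:block}
P(\partial A\lr\partial A')\leq1-c.
\end{equation}

(ii) Let $d_x$ be the distance from $x$ to the frozen lines, truncated to $[a,1]$. By FKG, (R1) and (R2), $|\la\sigma_x\ra|\leq C(a/d_x)^{1/8}$. So the mean of $\Phi^a(f)$ is at most $C\|f\|_2$. By (R1) and (R2), its variance is at most $C\|f\|_2^2$ in every field. Integrating the second derivative of the logarithmic moment generating function gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:strong}]
By comparing both boundary conditions with their maximum, we may assume that they are ordered. By the exchange symmetry, the total variation distance is then at most the probability that $S$ is connected to distance $L/20$.

Let $\Gamma$ be the union of the at most six lines carrying frozen spins. By (R4) and a union bound, except with probability $CL^2e^{-c\sqrt L}$, every blue path of diameter at least $\sqrt L$ stays within distance $4\sqrt L$ of $\Gamma$.

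In that case a connection from $S$ to distance $L/20$ must cross lengthwise a rectangle of length $cL$ and width $C\sqrt L$ along one of the lines, at distance at least $L/100$ from $S$. The rectangle can be taken from a list of $O(L)$ possibilities. Such a crossing traverses $c\sqrt L$ disjoint square annuli of fixed shape, in which the frozen spins of the two replicas agree. By \eqref{eq:block} and the Markov property, this has probability at most $e^{-c\sqrt L}$.
\end{proof}

\section{Local observables and the field}\label{app:complete}
We prove Lemma~\ref{lem:complete} by observing the spins through Gaussian noise, as in stochastic localization \cite{Eld13,EM22}. Step 3 is a version of the Aizenman--Wehr argument \cite{AW90}. Its comparison of connections with covariances follows \cite[Proposition 2.8]{JK26}; for disagreement percolation in a near-critical random field see \cite{DHX23}. Such planted measures have also been used in reconstruction problems for Ising interfaces \cite{Pl26}.

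Unless stated otherwise $h=1$. The limit in $a$ is always taken first. For a square $B$, $nB$ is the concentric square $n$ times as large.

\smallskip
\emph{Step 1: preliminaries.} Let $A\subset\operatorname{int}A_1$ be rectangles, and consider any field equal to $a^{15/8}$ on $A_1$. By Lemma~\ref{lem:basic}(i), the law of $\sigma_A$ is comparable to its law under the zero-field measure tilted by $e^{\Phi^a(A_1)}$. By Lemma~\ref{lem:basic}(ii), this law and the zero-field law have mutual densities bounded in every $L^p$. The bounds are uniform over small rectangles of fixed shape. We call this \emph{local equivalence}.

Let $r$ be the diameter of $A$. Define $\mathcal C_A$ as the event that a blue circuit with $\sigma=+1$ surrounds $A$ in $A_1$, and that
\[
(a/r)^{15/8}\,\#\{x\in A:x\lr\partial A_1\}\geq c.
\]
At zero field the circuit has probability bounded below, by (R3), symmetry and FKG. Next, \eqref{eq:arm} and $P(x\lr w)=\la\sigma_x\sigma_w\ra_0/4$ give $P(x\lr\partial A_1)\geq c(a/r)^{1/8}$. By \eqref{eq:arm}, two such connections from $x$ and $x'$ have probability at most $C(a/|x-x'|)^{1/4}$. The second moment method and FKG give $P(\mathcal C_A)\geq c$. By local equivalence this holds also when the field equals $a^{15/8}$ on a neighbourhood of $A_1$. For small squares $B$ we define $\mathcal C_B$ using $2B$ as the outer square.

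For $s>0$ and a set $V$, define the overlap
\[
R_V(\sigma,\sigma'):=sa^{7/4}\sum_{z\in V}\sigma_z\sigma_z'.
\]
By the Gaussian inequality \cite{New75}, zero-field correlations are at most the sum over pairings of products of two-point functions. Use Cauchy--Schwarz in that sum, together with $((2n-1)!!)^2\leq(2n)!$. For a square $B$ of side $r$, the zero-field expectation of $e^{\pm R_B}$ is then at most $\sum_{n\geq0}(Cs^2r^{7/2})^n$. With local equivalence, we get for every $p$
\begin{equation}\label{eq:overlap}
\|e^{R_B}-1\|_p\to0\quad\text{as }sr^{7/4}\to0,\text{ uniformly in $a\le r\le1$.}
\end{equation}
For fixed $s$ and a fixed finite union $V$ of dyadic squares, all moments of $e^{R_V}$ are bounded. To see this, tile $V$ by small squares, split them into a bounded number of well-separated families, and use H\"older's inequality and Lemma~\ref{lem:basic}(i).

\smallskip
\emph{Step 2: the observation.} Let $A\subset\operatorname{int}A'$. Choose $A_1$ slightly larger than $A$, and an annulus $V\subset\operatorname{int}A'$ made of dyadic squares which surrounds $A_1$ at a positive distance. Let $W_z$ be independent Brownian motions, and set
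\[
Y_z=Y_z^s:=sa^{7/4}\sigma_z+a^{7/8}W_z(s),\qquad z\in V.
\]
Given $Y$, the spins form an Ising model with the additional field $Y$. Let $P_Y$ be the corresponding two-replica law.

Let $\mathsf Q$ be the law of $Y$ without the term containing $\sigma$. The likelihood is $\mathsf L(\sigma)=\exp\sum_z(Y_z\sigma_z-sa^{7/4}/2)$, and
\begin{equation}\label{eq:repl}
\mathsf Q\big[\mathsf L(\sigma^1)\cdots\mathsf L(\sigma^n)\big]=\exp\sum_{i<j}R_V(\sigma^i,\sigma^j).
\end{equation}

\smallskip
\emph{Step 3: $\lim_a\mathbb E\,P_Y(A\lr\partial A')$ can be made arbitrarily small.} Tile $V$ by squares $B$ of small dyadic side $r$, and take $s=\theta r^{-7/4}$.

Call $B$ \emph{good} if $\mathcal C_B$ has probability at least $c_1$ when only the part of $Y$ in $4B$ is added to the field. Here $2c_1$ is the lower bound of Step 1. With $\mathsf L$ restricted to $4B$, this probability is
\[
\la1_{\mathcal C_B}\mathsf L(\sigma)\mathsf L(\sigma')\ra\big/\la\mathsf L\ra^2.
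\]
By \eqref{eq:repl} and \eqref{eq:overlap}, as $\theta\to0$ the numerator differs from $P(\mathcal C_B)$, and $\la\mathsf L\ra$ from $1$, by quantities tending to $0$ in $L^2(\mathsf Q)$.

Given $Y$ outside $8B$, the density of $Y$ on $4B$ with respect to $\mathsf Q$ is at most $C\la\mathsf L\ra$, by Lemma~\ref{lem:basic}(i). So the conditional probability that $B$ is not good is at most $\eta$, where $\eta\to0$ as $\theta\to0$. By the same lemma, $P_Y(A\lr16B)$ changes by a bounded factor when $Y$ is changed in $8B$. Therefore
\begin{equation}\label{eq:bad}
\mathbb E\big[1_{B\text{ not good}}\,P_Y(A\lr B)\big]\leq C\eta\,\mathbb E\,P_Y(A\lr16B).
\end{equation}

If $B$ is good, then $P_Y(\mathcal C_B)\geq c$ by Lemma~\ref{lem:basic}(i). On $\mathcal C_A\cap\mathcal C_B\cap\{A\lr B\}$, the points counted in $\mathcal C_A$ are connected to those counted in $\mathcal C_B$. By FKG,
\begin{equation}\label{eq:good}
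\operatorname{Cov}_Y(\Phi^a(A),\Phi^a(B))\geq cr^{15/8}P_Y(A\lr B).
\end{equation}
These covariances are nonnegative for all $B$.

Let $u_s=\mathbb E[\Phi^a(A)\mid Y^s]$, which is a martingale in $s$. Let $\overline W_s$ be $\sum_zW_z(s)$ normalized to have variance $1$. The variable $\Phi^a(V)+\sqrt{|V|/s}\;\overline W_s$ is a function of $Y$, and $\overline W_s$ is independent of $\sigma$. Hence
\[
\mathbb E\operatorname{Cov}_Y(\Phi^a(A),\Phi^a(V))=\sqrt{|V|/s}\;\mathbb E[u_s\overline W_s].
\]
For $\alpha\in(0,1)$,
\[
\mathbb E[u_s\overline W_s]\leq\|u_s-u_{\alpha s}\|_2+\sqrt\alpha\,\|u_{\alpha s}\|_2.
\]
Since $\lim_a\|u_s\|_2^2$ is increasing and bounded in $s$, it follows that $\lim_a\mathbb E[u_s\overline W_s]\to0$ as $s\to\infty$.

Put $N=r\lim_a\sum_B\mathbb E\,P_Y(A\lr B)$. Except for $O(1/r)$ squares near $\partial V$, each $16B$ is covered by a bounded number of tiles. Also $r^{-15/8}s^{-1/2}=\theta^{-1/2}r^{-1}$. So \eqref{eq:bad} and \eqref{eq:good} give, as $r\to0$ with $\theta$ fixed,
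\[
N\leq o(1)+C\eta(N+1).
\]
Thus $N$ is small if we choose $\theta$ and then $r$ small. A path from $A$ to $\partial A'$ meets at least $c/r$ tiles, so $\lim_a\mathbb E\,P_Y(A\lr\partial A')\leq CN$. This proves the claim.

Now let $F$ depend on the spins in $A$ and $\psi$ on those outside $\operatorname{int}A'$, with $|F|,|\psi|\leq1$. Exchanging the replicas on the clusters that meet $A$ gives $|\operatorname{Cov}_Y(F,\psi)|\leq CP_Y(A\lr\partial A')$. So for any $\epsilon>0$ we can fix $s$ such that, uniformly in $F$ and $\psi$,
\begin{equation}\label{eq:decouple}
\lim_a\big|\mathbb E\big[\psi\,(F-\mathbb E[F\mid Y])\big]\big|\leq\epsilon.
\end{equation}

\smallskip
\emph{Step 4: only block sums of $Y$ matter.} Let $Y^{(n)}$ be the vector of sums of $Y$ over the dyadic squares of side $2^{-n}$ in $V$. Put $Z_F=\la F\mathsf L\ra$ and $Z_F^{(n)}=\mathsf Q[Z_F\mid Y^{(n)}]$. Since $|Z_F^{(n)}|\leq Z_1^{(n)}$,
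\[
\mathbb E\big|\mathbb E[F\mid Y]-\mathbb E[F\mid Y^{(n)}]\big|\leq\mathsf Q|Z_F-Z_F^{(n)}|+\mathsf Q|Z_1-Z_1^{(n)}|.
\]
Let $R^{(n)}$ be the overlap $R_V$ computed after averaging the spins over these squares. Then
\[
\mathsf Q|Z_F-Z_F^{(n)}|^2=\big\la F(\sigma)\overline{F(\sigma')}\,\big(e^{R_V}-e^{R^{(n)}}\big)\big\ra.
\]
By Jensen's inequality under $\mathsf Q$, applied with $s$ replaced by $ps$, the $p$-th moment of $e^{R^{(n)}}$ is at most that of $e^{R_V}$.

At zero field, the second moment of $R_V-R^{(n)}$ is $s^2\|(1-P_n)H_a(1-P_n)\|^2_{\rm HS}$. Here $P_n$ is the averaging projection on $L^2(V)$ and $H_a$ has kernel $a^{-1/4}\la\sigma_x\sigma_w\ra_0$. By (R2), this kernel converges in $L^2(V\times V)$. So the second moment tends to $0$ as $a\to0$ and then $n\to\infty$. By local equivalence and the moment bounds, we may replace $Y$ by $Y^{(n)}$ in \eqref{eq:decouple}, at the cost of another $\epsilon$.

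Up to a constant factor, $Y^{(n)}$ is the vector of the variables $\Phi^a(B)$, over squares $B$ of side $2^{-n}$, plus an independent Gaussian vector whose law does not depend on $a$. Averaging $\mathbb E[F\mid Y^{(n)}]$ over this noise gives a function of the $\Phi^a(B)$ that is bounded by $1$ and Lipschitz, uniformly in $a$. Let $\chi$ be the limit of these functions along the ultrafilter. Then
\begin{equation}\label{eq:chi}
\lim_a\sup_{|\psi|\leq1}|\la\psi\,(F-\chi)\ra|\leq2\epsilon.
\end{equation}

\smallskip
\emph{Step 5: proof of Lemma~\ref{lem:complete}.} Take $A'\subset\operatorname{int}D$ close to $A$. By Lemma~\ref{lem:basic}, for every function $X$ of the spins in $A'$,
\[
\la Xe^{\zeta\Phi^a(D)}\ra^\xi_D=\la Xe^{\zeta\Phi^a(A')}\psi_\xi\ra,
\]
where $\psi_\xi$ depends on the spins on $\partial A'$. It is bounded uniformly in $a$, $\xi$ and $A'$.

By Lemma~\ref{lem:basic}(ii), if $A'$ is close enough to $A$, then $G^ae^{\zeta\Phi^a(A')}$ is close in $L^1$ to a bounded truncation $F$ of $G^ae^{\zeta\Phi^a(A)}$. By \eqref{eq:chi}, against the functions $\psi_\xi$ we may replace $F$ by a bounded continuous function $\chi$ of finitely many $\Phi^a(B)$.

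These variables and $\Phi^a(A')$ converge jointly in distribution and have uniform Gaussian tails. Polynomials are therefore dense in $L^2$ of the limit law. Choose a polynomial $P$ for which $\lim_a\|P-\chi e^{-\zeta\Phi^a(A')}\|_2$ is small. Then $Pe^{\zeta\Phi^a(A')}$ is close to $\chi$ in $L^1$, and the lemma follows. \qed

\end{document}
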